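# Multivariable H₂ model reduction with a constant-factor error guarantee

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study H₂ model reduction, the approximation of a stable linear system by a system of prescribed order $r$. The problem is nonconvex, and the standard methods can miss the optimal error by an arbitrarily large factor. We give a deterministic algorithm of polynomial cost that returns a stable model of order at most $r$, whose error is at most an absolute constant times the optimal error at order $r$. The constant does not depend on $r$, the original order, the numbers of inputs and outputs, or the poles. We use a normalization that resembles the orthonormalization that Le, Zheng, Riccietti and Gribonval introduced for butterfly factorization. We add a dimension-free eigenvalue inequality, which locates states that are cheap to remove, and a repair step, which keeps the errors from accumulating.

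## 1. Introduction

Linear systems $\dot x=Ax+Bu$, $y=Cx$ with a large number $n$ of states arise in circuit simulation, mechanics and control. Model reduction replaces such a system $G$ by one with $r<n$ states. A standard measure of the error is the H₂ norm,

$$\|G\|^2=\int_0^\infty\|Ce^{tA}B\|_F^2\,dt .$$

Three families of methods are in use.

1. **Truncation methods** [2, 3, 4] discard the states with the smallest Hankel singular values.
2. **Local methods** [5, 6, 7] search for a stationary point of the H₂ error.
3. **Global methods** [8, 9, 10] find the optimum of scalar problems, for special orders or at exponential cost.

Model reduction is also a structured factorization problem. A sampled impulse response is a product $C\,T\cdots T\,B$ with identical inner factors. The order is the rank of the block that links the inputs before a time cut to the outputs after it.

For products of $L$ sparse factors, Le, Zheng, Riccietti and Gribonval [1] come within a factor $\sqrt{L-1}$ of the best error. Their key idea is to orthonormalize the neighbouring factors before each local low-rank step. The local error then equals the global one, and the nesting of the low-rank blocks makes the errors at different cuts comparable. Orthonormal realizations play a similar role for linear systems. Here there are infinitely many cuts, all sharing one factor, so the errors cannot be summed cut by cut.

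### 1.1. Problem formulation and contributions

Let $G$ be stable, with $m$ inputs and $p$ outputs, and let

$$e_r(G)=\inf\{\|G-H\| : H \text{ stable of order at most } r\}.\tag{1.1}$$

Solving (1.1) globally is a long-standing problem, described as open in [10] even for $m=p=1$. We ask whether one can compute, at polynomial cost, a stable $\hat G$ of order at most $r$ with

$$\|G-\hat G\|\le K\,e_r(G).\tag{1.2}$$

To our knowledge, no published polynomial-time method achieves this, even with $K$ depending on $n,m,p,r$. We show that $K$ can be an absolute constant. Our contributions are:

1. To rewrite (1.1) exactly as an eigenvalue-constrained problem over a convex cone (Corollary 4.4).
2. To prove a weak-type inequality that bounds the eigenvalues of every element of this cone by a resolvent norm (Theorem 5.3).
3. To deduce a procedure that removes fifteen sixteenths of the excess states at a constant loss (Proposition 7.4).
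4. To reach order $r$ with no further loss than a constant, which proves (1.2) (Theorem 7.1).

| Method | Scope | Ratio $K$ |
|---|---|---|
| Balanced truncation [4] | any system | unbounded (Example 5.1) |
| Stationary points [5, 6, 7] | any system | unbounded (Example 5.1) |
| Polynomial equations [8] | scalar, $r=n-1$, exponential cost | 1 |
| Semidefinite relaxation [10] | scalar, $r=1$ | 1 |
| Algorithm 3 | any system, any $r$ | absolute constant |

The constant is very large, and costs are counted in exact arithmetic (Section 6.2).

### 1.2. Outline

Section 2 reviews earlier work and Section 3 fixes notation. Section 4 introduces certificates, and Section 5 states the eigenvalue inequality. Section 6 describes the algorithm and Section 7 proves the guarantee. Two longer proofs are given in the appendices.

## 2. Related work

***Local methods.*** First-order conditions for (1.1) go back to Meier and Luenberger [5]. They underlie the iterative rational Krylov algorithm [6] and its multivariable versions [7]. These conditions do not compare a stationary point with the optimum.

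***Global methods and lower bounds.*** Algebraic methods describe all critical points of a scalar problem [8, 9]. The closest algorithmic work is that of Zhu and Jaimoukha [10]. Their relaxation for scalar systems is proved exact for $r=1$ and observed to be exact for $r=2$. Lower bounds on $e_r$ for scalar functions appear in [11, 12], without an algorithm that matches them up to a constant.

***Guarantees in other settings.*** The Hankel-norm problem is solved exactly [2, 3]. For the H∞ norm, Megretski [13] obtains a ratio that grows with $r$. For tensor trains [14], butterfly matrices [1] and hierarchically semi-separable matrices [15], the cited ratios grow with the number of levels.

***Origin of the tools.*** Lemma 4.3 is a form of the Adamjan–Arov–Krein theorem [2], with formulas modelled on Glover's [3]. Lemma B.1 is a case of Peller's theorem on Hankel operators in Schatten classes [16, Chapter 6]. We prove both. The splitting of a weight into small and large values in Lemma B.2 follows Cwikel [17]. The case distinction in Section 7.3 was suggested by stability arguments in clustering [18].

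## 3. Preliminaries

### 3.1. Notations

We write $X^*$ for the adjoint, $\|X\|$ for the operator norm and $\|X\|_4=(\operatorname{tr}(X^*X)^2)^{1/4}$. For a matrix with real spectrum, $\lambda_j$ is the $j$-th largest eigenvalue. We abbreviate $aI-A$ as $a-A$.

A system is stable if all eigenvalues of $A$ have negative real part. Its order $\operatorname{ord}(G)$ is the size of a minimal realization. The infimum in (1.1) ranges over complex systems, and

$$|e_k(G)-e_k(H)|\le\|G-H\|.$$

The letters $c_0,c_1,\dots$ denote absolute constants.

### 3.2. Orthonormal realizations

A minimal realization is *orthonormal* if

$$A+A^*+C^*C=0 .$$

One is obtained from any minimal realization by a change of basis with the square root of the observability Gramian. The map $\mathcal Ox=(t\mapsto Ce^{tA}x)$ is then an isometry into $L^2(\mathbb R_+;\mathbb C^p)$. This is our counterpart of the orthonormalization in [1]. We apply it again after every reduction.

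The reachability Gramian $P\succ0$ is defined by $AP+PA^*+BB^*=0$.

## 4. Lyapunov certificates

In this section and the next, $G$ has order $n$ and an orthonormal realization $(A,B,C)$.

**Definition 4.1 (Certificates).** The cone of certificates and the cost of a certificate are

$$\mathcal K=\{Y=Y^* : A^*Y+YA\preceq0\},\qquad \operatorname{cost}(Y)=\operatorname{tr}(B^*YB).$$

Equivalently, $Y\in\mathcal K$ if the form $x^*Yx$ does not increase along $t\mapsto e^{tA}x$. The cone contains $I$. If $A^*Y+YA=-L^*L$, then

$$Y=\int_0^\infty e^{tA^*}L^*Le^{tA}dt\succeq0,\qquad \operatorname{cost}(Y)=\operatorname{tr}(LPL^*).$$

The first lemma expresses the nesting of the time cuts: an error measured at a later cut is no larger than at an earlier one.

**Lemma 4.2 (From models to certificates).** For every stable $H$ of order at most $k$ one can compute $Y_H\in\mathcal K$ with

$$0\preceq Y_H\preceq I,\qquad \operatorname{rank}(I-Y_H)\le k,\qquad \operatorname{cost}(Y_H)\le\|G-H\|^2 .$$

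There is also $Y_{\rm opt}\in\mathcal K$ with the first two properties and cost at most $e_k(G)^2$.

*Proof.* Let $(\hat A,\hat B,\hat C)$ be an orthonormal realization of $H$, with isometry $\hat{\mathcal O}$. The matrix $R=\hat{\mathcal O}^*\mathcal O$ solves $\hat A^*R+RA+\hat C^*C=0$. Set $Y_H=I-R^*R$. Then $x^*Y_Hx$ is the squared distance from $\mathcal Ox$ to the range of $\hat{\mathcal O}$. This gives the three properties, the last by summing over the columns of $B$.

The left shift by $h\ge0$ is a contraction of $L^2(\mathbb R_+)$. It preserves the range of $\hat{\mathcal O}$ and sends $\mathcal Ox$ to $\mathcal Oe^{hA}x$. The distance therefore does not increase along trajectories, so $Y_H\in\mathcal K$.

The certificates with the first two properties form a compact set, which gives $Y_{\rm opt}$. ∎

**Lemma 4.3 (From certificates to models).** Let $Y\in\mathcal K$, and let $0<\tau<\lambda_j(Y)$ not be an eigenvalue of $Y$. One can compute a stable $H$ of order at most $n-j$ with $\|G-H\|^2\le\operatorname{cost}(Y)/\tau$. It is real if $A,B,C,Y$ are real.

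The proof is in Appendix A.

We define $\operatorname{Round}(Y,j)$ as the model of Lemma 4.3 for an admissible $\tau\in[\lambda_j(Y)/2,\lambda_j(Y))$. If $G$ is real, we first replace $Y$ by the real certificate $Y+\bar Y\succeq Y$, whose cost is twice as large. In both cases

$$\|G-\operatorname{Round}(Y,j)\|^2\le 4\operatorname{cost}(Y)/\lambda_j(Y).\tag{4.1}$$

**Corollary 4.4 (Characterization of the optimal error).** For $k<n$,

$$e_k(G)^2=\min\{\operatorname{cost}(Y): Y\in\mathcal K,\ \lambda_{n-k}(Y)\ge1\}.$$

*Proof.* Use $Y_{\rm opt}$ for one inequality. For the other, let $\tau\uparrow1$ in Lemma 4.3. ∎

## 5. Finding states that are cheap to remove

### 5.1. Truncation and stationarity do not give the guarantee (1.2)

**Example 5.1.** Consider the transfer function $\operatorname{diag}\big(\frac1{s+1},\frac{2\varepsilon}{s+\varepsilon}I_r\big)$. The first mode has Hankel singular value $1/2$ and the others have Hankel singular value $1$.

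Balanced truncation to order $r$ removes the first mode, with squared error $1/2$. The result is also a stationary point of (1.1), because every tangent direction has zero $(1,1)$ entry. Removing another mode instead gives squared error $2\varepsilon$. The ratio is unbounded as $\varepsilon\to0$.

### 5.2. A resolvent inequality

Let $\alpha_1,\dots,\alpha_n$ be the eigenvalues of $A$. For $\operatorname{Re}a>0$ put

$$\sigma_\nu(a)=\frac{4\operatorname{Re}a\,|\operatorname{Re}\alpha_\nu|}{|a-\alpha_\nu|^2},\qquad \delta=\frac1{8\pi c_1n^4},$$

where $c_1\ge1$ is the constant of Lemma B.1. The *net* $\mathcal N$ consists, for each $\nu$, of those points

$$b=i\operatorname{Im}\alpha_\nu+|\operatorname{Re}\alpha_\nu|\,(5/4)^h(1+il/4),\qquad h,l\in\mathbb Z,$$

that satisfy $\sigma_\nu(b)\ge\delta/2$. With $\rho=(5/4)^h$, this condition forces $\delta/8\le\rho\le8/\delta$ and $|l|\le4\sqrt{8/(\rho\delta)}$. Hence $|\mathcal N|=O(n/\delta)=O(n^5)$.

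For positive definite $Q\in\mathcal K$ define

$$\mathcal M(Q)=\max_{a\in\mathcal N}\ 2\operatorname{Re}a\ \big\|P^{-1/2}(a-A)^{-1}Q^{-1/2}\big\|^2 .$$

The factor $Q^{-1/2}$ orthonormalizes the states for the metric $Q$. One singular vector then yields a certificate.

**Lemma 5.2 (Atoms).** One can compute $W\in\mathcal K$ and $\xi\in\mathbb C^n$ with

$$W\succeq\xi\xi^*,\qquad \xi^*Q^{-1}\xi=1,\qquad\operatorname{cost}(W)=1/\mathcal M(Q).$$

*Proof.* Let $a$ attain the maximum, and let $v$ be a leading left singular vector of the corresponding matrix. Put $\ell=v^*P^{-1/2}/\sqrt{\mathcal M(Q)}$. Define $W$ and $\xi$ by

$$A^*W+WA=-\ell^*\ell,\qquad \xi^*=\sqrt{2\operatorname{Re}a}\;\ell(a-A)^{-1}.$$

The two equalities follow directly. By the Cauchy–Schwarz inequality,

$$x^*Wx=\int_0^\infty|\ell e^{tA}x|^2dt\ \ge\ 2\operatorname{Re}a\,\Big|\int_0^\infty e^{-at}\ell e^{tA}x\,dt\Big|^2=|\xi^*x|^2 .\qquad∎$$

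The next theorem says that, per large eigenvalue, this atom is as cheap as any certificate, up to a constant.

**Theorem 5.3 (Weak-type inequality).** For all $Y,Q\in\mathcal K$ with $Q\succ0$, and all $1\le j\le n$,

$$j\,\lambda_j(Q^{-1}Y)\le c_0\,\mathcal M(Q)\operatorname{cost}(Y).$$

The proof is in Appendix B.

## 6. Reduction algorithm with error guarantees

### 6.1. Description

In Algorithm 1, the order $n$, the certificates and the net are those of the current model $H$.

> **Algorithm 1.** $\operatorname{Step}(H,k)$, for $H$ of order $n>k$.
> 1. Orthonormalize $H$. Set $N=n-k$, $h=\lceil N/2\rceil$ and $Y=0$.
> 2. Repeat at most $h$ times, as long as $\lambda_h(Y)<1$: add to $Y$ the atom $W$ for $Q=I+Y$.
> 3. Choose $j\in\{1,\dots,h\}$ maximizing $j^2\lambda_j(Y)$, and return $\operatorname{Round}(Y,j)$.

> **Algorithm 2.** $\operatorname{Reduce}(H,k)$, for $\operatorname{ord}(H)>k$.
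> 1. Set $N_0=\operatorname{ord}(H)-k$.
> 2. While $\operatorname{ord}(H)-k>N_0/16$, replace $H$ by $\operatorname{Step}(H,k)$.
> 3. Return $H$.

Repeating Algorithm 2 would reach order $r$, but each pass could multiply the error by a constant. Algorithm 3 therefore returns to the original system $G$ after each pass, and allows a few of the removed states to be restored. Its certificates are those of $G$.

> **Algorithm 3.** Input: a stable $G$ of order $n$, and $r<n$.
> 1. Set $H=G$ and start an empty list.
> 2. While $d:=\operatorname{ord}(H)-r\ge1$, set $s=\lfloor d/8\rfloor$ and do the following.
>    - (a) If $s<r$, add $\operatorname{Reduce}(H,r-s-1)$ to the list.
>    - (b) Set $H'=\operatorname{Reduce}(H,r)$ and $k=\operatorname{ord}(H')$. Let $U$ have $n-k$ orthonormal columns in $\ker(I-Y_{H'})$.
>    - (c) Find a feasible point, of cost at most twice the optimum, of
>      $$\min\ \operatorname{cost}(Y)\quad\text{s.t.}\quad Y\in\mathcal K,\quad S\succeq0,\quad U^*YU+S\succeq I,\quad\operatorname{tr}S\le s.\tag{6.1}$$
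>    - (d) Set $H=\operatorname{Round}(Y,\,n-k-2s)$.
> 3. Add $H$ to the list, and return the listed model closest to $G$.

### 6.2. Complexity analysis

We work in exact arithmetic and count a Schur or singular value decomposition of size $n$ as $O(n^3)$ operations.

**Proposition 6.1.** Algorithm 3 is well defined, and every listed model has order at most $r$. It solves at most $1+\log_2n$ semidefinite programs (6.1), and otherwise uses $O\big((n^{10}+n^3(m+p))\log n\big)$ operations.

*Proof.* Each call to Step lowers the order, by Lemma 7.3 below, so Reduce terminates. The model in (a) has order at most $r-s-1+(d+s+1)/16$. This is at most $r$ because $d<8(s+1)$.

In (b) we have $k\le r+d/16$, so $k+2s\le r+5d/16<n$. Problem (6.1) is feasible, with $Y=I$ and $S=0$. If $U^*YU$ has $\nu$ eigenvalues below $1/2$, the constraints give $\nu/2\le\operatorname{tr}S\le s$. Therefore

$$\lambda_{n-k-2s}(Y)\ge1/2 .\tag{6.2}$$

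So (d) is well defined, and the new value of $d$ is at most $5d/16$. This bounds the number of rounds.

Each call to Reduce makes at most $n$ steps and computes at most $n^2$ atoms. Each atom takes $O(n^5)$ singular value decompositions. ∎

The accuracy needed in (6.1) depends on the input only. Let $AP_1+P_1A^*=-I$. Every feasible $Y$ has $\operatorname{tr}Y\ge1$, so the optimal value lies between $\lambda_n(P)/\|P_1\|$ and $\|G\|^2$. Interior-point methods [19] solve (6.1) to the required accuracy at a cost polynomial in $n$ and in the logarithm of the conditioning of $G$.

## 7. Guarantees on the approximation error

### 7.1. Main results

**Theorem 7.1 (Quasi-optimality of Algorithm 3).** There is an absolute constant $K$ with the following property. For every stable $G$, with any numbers of inputs and outputs, and every $r<\operatorname{ord}(G)$, Algorithm 3 returns a stable $\hat G$ of order at most $r$ such that

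$$\|G-\hat G\|\le K\,e_r(G).$$

If $G$ is real, so is $\hat G$.

**Corollary 7.2 (Discrete time).** The same holds for realizations $(A_d,B,C_d)$ of spectral radius less than one, with the squared norm $\sum_{t\ge0}\|C_dA_d^tB\|_F^2$.

*Proof.* Put $A=(A_d-I)(A_d+I)^{-1}$ and $C=\sqrt2\,C_d(A_d+I)^{-1}$. This is a bijection between stable realizations of equal size. For two systems, it turns the equation $R=\hat A_d^*RA_d+\hat C_d^*C_d$ into $\hat A^*R+RA+\hat C^*C=0$. It thus preserves the inner products $\operatorname{tr}(\hat B^*RB)$, and hence all distances. ∎

### 7.2. Removing most of the excess states

**Lemma 7.3.** Algorithm 1 returns a stable $H'$ of order at most $n-j$, where $1\le j\le N$, and

$$\|H-H'\|\le c_2\,\frac jN\,e_k(H).$$

*Proof.* Write $e=e_k(H)$, and take $Y_{\rm opt}$ from Lemma 4.2 for $H$ and $k$.

Whenever an atom is added, $Y$ has at least $n-h+1$ eigenvalues below $1$. The span of their eigenvectors meets $\ker(I-Y_{\rm opt})$ in dimension at least $N-h+1\ge N/2$. On this intersection,

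$$x^*Y_{\rm opt}x=\|x\|^2\ge\tfrac12x^*Qx .$$

Theorem 5.3, applied to $Y_{\rm opt}$, gives $N/4\le c_0\mathcal M(Q)e^2$. Each atom thus costs at most $4c_0e^2/N$, and at the end $\operatorname{cost}(Y)\le4c_0e^2$.

We claim that $j^2\lambda_j(Y)\ge2^{-16}h^2$ for some $j\le h$. If $\lambda_h(Y)\ge1$, take $j=h$.

Otherwise $h$ atoms were added. Let $\Xi$ be the running sum of the matrices $\xi\xi^*$, so that $\Xi\preceq Y$ at all times. Each addition multiplies $\det(I+\Xi)$ by

$$1+\xi^*(I+\Xi)^{-1}\xi\ \ge\ 1+\xi^*Q^{-1}\xi=2 .$$

The final $\Xi$ has rank at most $h$. If the claim failed, the inequality $\log(1+x)\le4x^{1/4}$ would give

$$h\log2\le\sum_{j\le h}\log\big(1+\lambda_j(\Xi)\big)\le\frac14\sum_{j\le h}\sqrt{h/j}\le\frac h2,$$

which is false. The claim, (4.1) and $h\ge N/2$ prove the lemma with $c_2=2^{11}\sqrt{c_0}$. ∎

The bound is linear in $j/N$, so the triangle inequality is enough to combine steps.

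**Proposition 7.4.** Algorithm 2 returns a stable model of order at most $k+N_0/16$, at distance at most $c_3\,e_k(H)$ from its input $H$.

*Proof.* Let $H_0=H,H_1,\dots$ be the successive models, with values $N_i,j_i$ in Algorithm 1. Every executed step has $N_i>N_0/16$, $j_i\le N_i$ and $N_{i+1}\le N_i-j_i$. Hence $\sum_ij_i\le N_0$ and $\sum_i j_i/N_i\le16$.

Put $D_i=e_k(H)+\|H-H_i\|$. Then $e_k(H_i)\le D_i$, so Lemma 7.3 gives

$$D_{i+1}\le(1+c_2j_i/N_i)D_i .$$

The result follows with $c_3=\exp(16c_2)$. ∎

### 7.3. Proof of Theorem 7.1

Stability, the order bound and realness hold by construction and Proposition 6.1. Write $e=e_r(G)$, and take $Y_{\rm opt}$ from Lemma 4.2 for $G$ and $r$. Call a model $H$ *accurate* if $\|G-H\|\le8e$. The initial model is accurate.

Consider a round that starts from an accurate $H$. We show that either the next $H$ is accurate, or step (a) lists a model with error at most $Ke$. Since $e_r(H)\le9e$, Proposition 7.4 gives

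$$\|G-H'\|\le c_4e,\qquad c_4=8+9c_3 .$$

*Case 1: $U^*Y_{\rm opt}U$ has at most $s$ eigenvalues below $1/4$.* Let $S$ be the orthogonal projector onto their eigenvectors. Then $(4Y_{\rm opt},S)$ is feasible for (6.1), so the computed $Y$ has cost at most $8e^2$. By (6.2) and (4.1), the new model has squared error at most $64e^2$. It is accurate, however large $c_4$ is.

*Case 2: there are at least $s+1$ such eigenvalues.* Choose $V_1$ with $n-r$ orthonormal columns in $\ker(I-Y_{\rm opt})$. Choose $V_2$ with $s+1$ orthonormal columns in the range of $U$, such that $V_2^*Y_{\rm opt}V_2\preceq\frac14I$. Then

$$V_1V_1^*\preceq Y_{\rm opt},\qquad V_2V_2^*\preceq Y_{H'},\qquad\|V_1^*V_2\|\le\tfrac12 .$$

The matrix $V=[V_1\ V_2]$ therefore satisfies $V^*V\succeq\frac12I$. Its columns are independent, so $s+1\le r$ and step (a) is executed. Moreover $VV^*\preceq Y_{\rm opt}+Y_{H'}$, and so

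$$\lambda_{n-r+s+1}(Y_{\rm opt}+Y_{H'})\ge\tfrac12 .$$

Applying Corollary 4.4 to $2(Y_{\rm opt}+Y_{H'})$ gives

$$e_{r-s-1}(G)\le c_5e,\qquad c_5=\sqrt{2(1+c_4^2)} .$$

Hence $e_{r-s-1}(H)\le(c_5+8)e$. By Proposition 7.4, the model listed in (a) has error at most $Ke$, where $K=8+c_3(c_5+8)$.

If every round is in Case 1, the final $H$ is accurate and is listed. Otherwise, the first round in Case 2 starts from an accurate model and lists one with error at most $Ke$. The algorithm returns the best listed model. ∎

## 8. Conclusion

H₂ model reduction admits a constant-factor approximation of polynomial cost, at the prescribed order and for any numbers of inputs and outputs. Three questions remain.

***Size of the constant.*** The constant $K$ is exponential in $c_2$. We have not tried to optimize it, and the best achievable ratio is not determined here.

***Finite precision and practical cost.*** We give neither a rounding-error analysis nor numerical experiments. The net dominates the operation count. Any faster way of approximating $\mathcal M(Q)$ within a constant could replace it.

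***Other norms.*** The quadratic cost of a certificate is specific to H₂. The argument does not cover the H∞ norm.

## Appendix A. Proof of Lemma 4.3

Put $J=I-Y/\tau$. It is invertible and has $k\le n-j$ positive eigenvalues. Write $A^*Y+YA=-\tau L^*L$ and define $\tilde A=A-J^{-1}L^*L$. Then

$$A^*J+JA=L^*L-C^*C,\qquad\tilde A^*J+J\tilde A=-C^*C-L^*L.\tag{A.1}$$

If $\tilde Av=i\omega v$ with $\omega$ real, the second identity gives $Lv=0$. Then $Av=i\omega v$, so $v=0$. Hence $\tilde A$ has no imaginary eigenvalue.

For $v$ in the stable subspace of $\tilde A$, (A.1) gives

$$v^*Jv=\int_0^\infty\big(\|Ce^{t\tilde A}v\|^2+\|Le^{t\tilde A}v\|^2\big)dt .$$

If this vanishes, then $e^{t\tilde A}v=e^{tA}v$ and $\mathcal Ov=0$, so $v=0$. Thus $J$ is positive definite on the stable subspace. Integrating over negative times shows that $J$ is nonpositive on the antistable subspace. The stable subspace therefore has dimension $k$.

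Choose a basis $V$ of it with $V^*JV=I$. Define $H=(\hat A,\hat B,\hat C)$ by

$$\tilde AV=V\hat A,\qquad R=V^*J,\qquad\hat B=RB,\qquad\hat C=CV .$$

The matrix $\hat A$ is stable, and all these matrices can be taken real for real data. By (A.1),

$$\hat A^*R+RA+\hat C^*C=V^*(A^*J-L^*L+JA+C^*C)=0,\qquad \hat A+\hat A^*\preceq-\hat C^*\hat C .$$

The first relation says that $\int_0^\infty e^{t\hat A^*}\hat C^*Ce^{tA}dt=R$. The second says that the observability Gramian of $H$ is at most $I$. Hence

$$\int_0^\infty\|Ce^{tA}x-\hat Ce^{t\hat A}Rx\|^2dt\le\|x\|^2-\|Rx\|^2 .$$

Write $x=VRx+w$, so that $V^*Jw=0$. The range of $V$ is a maximal subspace on which $J$ is positive definite, so $w^*Jw\le0$. Thus $x^*Jx\le\|Rx\|^2$, and the integral is at most $x^*(I-J)x=x^*Yx/\tau$. Summing over the columns of $B$ finishes the proof. ∎

## Appendix B. Proof of Theorem 5.3

### B.1. Normalization

The matrix $C$ plays no part in the statement, which is invariant under a change of state basis. We may thus assume $Q=I$. Then $A+A^*=-D^*D$ for some $D$, and $\|(a-A)^{-1}\|\le1/\operatorname{Re}a$.

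The case $\lambda_j(Y)=0$ is trivial, so we scale $Y$ to have $\lambda_j(Y)=1$. The matrix $Y'=Y(I+Y)^{-1}$ satisfies

$$x^*Y'x=\min_{x_1+x_2=x}\big(x_1^*Yx_1+\|x_2\|^2\big).$$

Both forms on the right are nonincreasing along trajectories, so $Y'\in\mathcal K$. Also $Y'\preceq Y$, $Y'\preceq I$ and $\operatorname{tr}(Y')^2\ge j/4$. It therefore suffices to prove that

$$\operatorname{tr}Y^2\le\frac{c_0}8\,\mathcal M\operatorname{cost}(Y)+\frac18\qquad\text{for all }Y\in\mathcal K\text{ with }Y\preceq I,\tag{B.1}$$

where $\mathcal M=\mathcal M(I)$.

Fix such a $Y$ and write $A^*Y+YA=-L^*L$ with $L\in\mathbb C^{n\times n}$. For $a=y+i\beta$ with $y>0$, put

$$Z(a)=y^{3/2}L(a-A)^{-2},\qquad d\mu(a)=y^{-2}\,dy\,d\beta,\qquad F(\omega)=L(i\omega-A)^{-1}B .$$

By Plancherel's theorem, $\int\|F\|_F^2\,d\omega=2\pi\operatorname{cost}(Y)$.

### B.2. From eigenvalues to local coefficients

**Lemma B.1.** There is an absolute $c_1\ge1$ with $\operatorname{tr}Y^2\le c_1\int\|Z(a)\|_4^4\,d\mu(a)$.

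*Proof.* Let $f(t)=Le^{tA}D^*$, and let $\Gamma$ be the operator on $L^2(\mathbb R_+)$ with kernel $f(t+t')$. It is the composition of $\mathcal Ru=\int_0^\infty e^{tA}D^*u(t)\,dt$ with $x\mapsto Le^{tA}x$. Since $\mathcal R\mathcal R^*=I$, we have $\|\Gamma\|_4^4=\operatorname{tr}Y^2$. Applying $\mathcal R$ to exponentials also gives $\|(a-A)^{-1}D^*\|\le(2y)^{-1/2}$.

Let $g_y(t)=t^2e^{-yt}f(t)$ for $t\ge0$, and $g_y(t)=0$ for $t<0$. Its Fourier transform is $\hat g_y(\beta)=2L(a-A)^{-3}D^*$, so $\|y^2\hat g_y(\beta)\|_4\le\sqrt2\|Z(a)\|_4$. Setting $\eta(y)^4=y^7\int\|\hat g_y\|_4^4\,d\beta$, we get

$$\int_0^\infty\eta(y)^4\,\frac{dy}y\le4\int\|Z\|_4^4\,d\mu.\tag{B.2}$$

Let $\Gamma_y$ be the operator on $L^2(\mathbb R)$ with kernel $g_y(t+t')$. Then $\Gamma_y\Gamma_y^*$ is the Fourier multiplier with symbol $\hat g_y\hat g_y^*$. For an interval $\Delta$,

$$\|1_\Delta\Gamma_y\|_4^4\le\|1_\Delta\Gamma_y\Gamma_y^*\|_{\rm HS}^2=\frac{|\Delta|}{2\pi}\,y^{-7}\eta(y)^4 .$$

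The same bound holds for $\Gamma_y1_\Delta$.

For $i,j\in\mathbb Z$, let $\Gamma_{ij}$ be the block of $\Gamma$ on $[2^i,2^{i+1})\times[2^j,2^{j+1})$. Use the identity $f(t)=4\int_0^\infty ye^{-yt}g_y(t)\,dy$. On this block the factor $e^{-yt}e^{-yt'}$ acts by two multiplication operators, whose norms have product at most $\exp(-2^{\max(i,j)}y)$. Applying the last bound to the shorter interval gives

$$\|\Gamma_{ij}\|_4\le4\cdot2^{-|i-j|/4}\gamma_{\max(i,j)},\qquad\gamma_l=\int_0^\infty\psi(2^ly)\,\eta(y)\,\frac{dy}y,$$

where $\psi(x)=x^{1/4}e^{-x}$.

Both $\int_0^\infty\psi(x)\,dx/x$ and $\sup_y\sum_l\psi(2^ly)$ are finite. By Hölder's inequality, $\sum_l\gamma_l^4$ is at most an absolute constant times the left side of (B.2).

For fixed $i-j$, the blocks have orthogonal domains and orthogonal ranges, so the fourth powers of their norms add. The triangle inequality over $i-j$ yields

$$\|\Gamma\|_4\le4\sum_{d\in\mathbb Z}2^{-|d|/4}\Big(\sum_l\gamma_l^4\Big)^{1/4}.\qquad∎$$

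### B.3. Points near the poles

Let $\Omega$ be the set of points $a$ with $\sigma_\nu(a)\ge\delta$ for some $\nu$.

For $a\in\Omega$, rounding $y$ down and $\beta$ to the nearest value on the grid of index $\nu$ gives a point $b$ with $\operatorname{Re}b\ge4y/5$ and $|a-b|\le y/4$. Then $\sigma_\nu(b)\ge(4/5)^3\sigma_\nu(a)\ge\delta/2$, so $b\in\mathcal N$.

In the identity $(a-A)^{-1}=(b-A)^{-1}\big[I+(b-a)(a-A)^{-1}\big]$, the bracket has norm at most $5/4$. As $(5/4)^3<2$, every row vector $\ell$ satisfies

$$y\,\|\ell(a-A)^{-1}\|^2\le\mathcal M\,\ell P\ell^*\qquad(a\in\Omega).\tag{B.3}$$

We use the Wiener–Masani factorization theorem [20]. If $W$ is a measurable matrix function on the imaginary axis with $I\preceq W\preceq cI$ for some $c$, then $W=O^*O$ almost everywhere, with $O$ and $O^{-1}$ bounded and analytic in the right half-plane.

Define $\chi(x)=x^2$ for $x\le1$ and $\chi(x)=\log(1+x)$ for $x>1$. Let $\pi_a(\omega)=y/\big(\pi(y^2+(\omega-\beta)^2)\big)$ be the Poisson kernel.

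**Lemma B.2.** For $a\in\Omega$ and $w(\omega)=y\mathcal M\,F(\omega)F(\omega)^*$,

$$\|Z(a)\|_4^4\le32\int\pi_a(\omega)\operatorname{tr}\chi(w(\omega))\,d\omega .$$

*Proof.* Identify $u\in L^2(\mathbb R_+;\mathbb C^n)$ with its Laplace transform $\hat u$. For a bounded Hermitian weight $W$, let $\mathcal T_W$ be the operator with quadratic form $\frac1{2\pi}\int\hat u^*W\hat u\,d\omega$. Define a linear map $T$ by

$$\ell_u=\int_0^\infty u(t)^*Le^{tA}dt,\qquad Tu=y\big(\ell_u(a-A)^{-1}\big)^* .$$

Since $Y\preceq I$, we have $\|\ell_u\|\le\|u\|$, and so $\|T\|\le1$.

The function $t\mapsto\ell_ue^{tA}B$ is the restriction to $t\ge0$ of a correlation with Fourier transform $\hat u^*F$. Hence $\ell_uP\ell_u^*\le\frac1{2\pi}\int\|\hat u^*F\|^2d\omega$. Together with (B.3), this gives $T^*T\preceq\mathcal T_w$.

Let $E$ be the isometry $v\mapsto\sqrt{2y}\,e^{-\bar at}v$. Then

$$TE=\sqrt2\,Z(a)^*,\qquad E^*u=\sqrt{2y}\,\hat u(a),\qquad E^*\mathcal T_WE=\int\pi_aW\,d\omega .$$

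Split $w=w_0+w_1$ pointwise, where $w_0$ carries the eigenvalues at most $1$ and $w_1$ the others. Put

$$\Lambda=(I+\mathcal T_{w_1})^{-1},\qquad X_0=E^*\mathcal T_{w_0}E,\qquad X_1=E^*(I-\Lambda)E .$$

Both $(I-\Lambda)^2$ and $\Lambda\mathcal T_{w_1}\Lambda=\Lambda-\Lambda^2$ are at most $I-\Lambda$. Also $\|\mathcal T_{w_0}\|\le1$. For every vector $v$ we obtain

$$\|T(I-\Lambda)Ev\|^2\le v^*X_1v,\qquad \|T\Lambda Ev\|^2\le(2v^*X_0v+2v^*X_1v)+v^*X_1v .$$

The second bound uses $T^*T\preceq\mathcal T_{w_0}+\mathcal T_{w_1}$, with $\Lambda Ev=Ev-(I-\Lambda)Ev$ in the $w_0$ term. Therefore $(TE)^*TE\preceq4X_0+8X_1$, and

$$4\|Z(a)\|_4^4\le32\operatorname{tr}X_0^2+128\operatorname{tr}X_1^2 .$$

By convexity, $\operatorname{tr}X_0^2\le\int\pi_a\operatorname{tr}w_0^2\,d\omega$.

For $X_1$, factor $I+w_1=O^*O$, and let $M$ be multiplication by $O^{-1}$. Then $\Lambda=MM^*$ and $E^*M=O(a)^{-1}E^*$, so $I-X_1=O(a)^{-1}(O(a)^{-1})^*$. The function $\log|\det O|$ is bounded and harmonic, and $0\preceq X_1\prec I$. Hence

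$$\operatorname{tr}X_1^2\le\operatorname{tr}X_1\le-\log\det(I-X_1)=\int\pi_a\operatorname{tr}\log(I+w_1)\,d\omega .$$

Adding the two estimates proves the lemma. ∎

Now $\int\pi_a(\omega)\,d\beta=1$. Moreover, $\int_0^\infty\chi(y\lambda)\,y^{-2}dy=(1+2\log2)\lambda\le3\lambda$ for $\lambda\ge0$. Apply this to each eigenvalue of $\mathcal MF(\omega)F(\omega)^*$. Lemma B.2 and Tonelli's theorem give

$$\int_\Omega\|Z\|_4^4\,d\mu\le96\,\mathcal M\int\|F\|_F^2\,d\omega=192\pi\,\mathcal M\operatorname{cost}(Y).\tag{B.4}$$

### B.4. Points far from the poles

Let $\theta(z)=\prod_\nu(z+\bar\alpha_\nu)/(z-\alpha_\nu)$. Each entry $\varphi$ of $L(z-A)^{-1}$ is strictly proper with denominator $\det(z-A)$. It thus lies in the model space $H^2\ominus\theta H^2$. The reproducing kernel of that space [21] gives

$$2y|\varphi(a)|^2\le(1-|\theta(a)|^2)\|\varphi\|^2\le\|\varphi\|^2\sum_\nu\sigma_\nu(a).$$

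The squared norms of the entries sum to $\operatorname{tr}Y\le n$. Hence

$$\|Z(a)\|_4^4\le\big(y\|L(a-A)^{-1}\|_F^2\big)^2\le\frac{n^3}4\sum_\nu\sigma_\nu(a)^2 .$$

Substitute $\zeta=(a+\bar\alpha_\nu)/(a-\alpha_\nu)$. Then $\sigma_\nu=1-|\zeta|^2$, and $\sigma_\nu^2\,d\mu$ is four times the area measure of the unit disc. So $\int_{\sigma_\nu<\delta}\sigma_\nu^2\,d\mu=4\pi\delta$, and

$$\int_{\Omega^c}\|Z\|_4^4\,d\mu\le\pi n^4\delta=\frac1{8c_1}.\tag{B.5}$$

Lemma B.1, (B.4) and (B.5) give (B.1) with $c_0=1536\pi c_1$. This proves Theorem 5.3. ∎
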